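# The weight-monodromy conjecture for ramified covers and for nonabelian complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ℓ-adic weight-monodromy conjecture over a $p$-adic field passes from a smooth projective variety to every smooth finite cover that is totally ramified along an ample divisor. This extends T. Ito's theorem on $p$-adically uniformized varieties to all towers of such covers, with no hypothesis on their reduction. We also extend Scholze's theorem from complete intersections in toric varieties to zero loci in nonabelian GIT quotients, such as Grassmannians. Finally, we prove the monodromy bound predicted for the middle compactly supported cohomology of every smooth affine variety, and the local weight-monodromy conjecture of Hansen and Zavyalov.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$ with uniformizer $\varpi$ and absolute Galois group $G_K$, and let $\ell\ne p$. Write $H^i(X)=H^i_{\text{ét}}(X_{\overline K},\mathbb Q_\ell)$, and similarly $H^i_c(X)$. These spaces carry a monodromy filtration $\mathrm M_\bullet$ and a filtration $\mathrm W_\bullet$ by Frobenius weights. We call a representation *pure of weight $w$* if $\mathrm M_j=\mathrm W_{w+j}$ for all $j$. Deligne's weight-monodromy conjecture (WMC) for a smooth proper variety $X$ says that $H^i(X)$ is pure of weight $i$ for every $i$.

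### 1.1. Previous results

The conjecture is open in dimension at least three. Besides good reduction, abelian varieties, surfaces [RZ, dJ], and cases treated by automorphic methods, the main known results are these.

* T. Ito [It] proved WMC for $X_\Gamma=\Gamma\backslash\Omega^d_K$. Here $\Omega^d_K$ is Drinfeld's space and $\Gamma\subset \mathrm{PGL}_{d+1}(K)$ is discrete, cocompact and torsion-free. Dat [Da] treated Drinfeld's étale covers of $\Omega^d_K$, and Mieda [Mi] treated products of Drinfeld spaces.
* Scholze [Sch] proved WMC for set-theoretic complete intersections in smooth projective toric varieties. See [BKV] for a $p$-adic analogue. Wear [We] proved it for complete intersections in abelian varieties.
* K. Ito and Zou [IZ] proved WMC for hyper-Kähler varieties.
* Hansen and Zavyalov [HZ] formulated a local conjecture for nearby cycles, a mixed characteristic analogue of a theorem of Gabber. They proved it for formal models whose generic fibre has étale coordinates locally on the model.

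### 1.2. New results

**Theorem A.** *Let $Y$ be a smooth projective variety over $K$.*

1. *Let $\pi\colon Y\to X$ be a finite surjective morphism to a smooth projective variety. Suppose that every geometric point outside some affine open subset $U\subset X$ has exactly one preimage. Then $H^i(Y)/\pi^*H^i(X)$ is pure of weight $i$ for all $i$. Hence WMC holds for $Y$ if and only if it holds for $X$.*
2. *Let a finite group $\Delta$ act on $Y$ over $K$. Suppose that $\Delta$ is generated by elements each of which fixes some ample effective divisor pointwise. Then $H^i(Y)/H^i(Y)^\Delta$ is pure of weight $i$ for all $i$.*

Part 1 applies to a cyclic cover $z^k=s$, where $L$ is ample and $s\in H^0(X,L^k)$ has smooth zero divisor. Together with [It, Theorem 1.2], it gives the following.

**Corollary.** *Let $Y_r\to\cdots\to Y_0=X_\Gamma$ be a tower of cyclic covers of arbitrary degrees, each totally branched along a smooth ample divisor. Then WMC holds for $Y_r$.*

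Ito's theorem is the case $r=0$. His proof uses an explicit semistable model whose strata have only algebraic cohomology. Here $p$ may divide the degrees, and the branch divisors may have arbitrarily bad reduction. One may also replace $X_\Gamma$ by any smooth projective variety for which WMC is known.

For the next theorem, let $G$ be a connected reductive group over $K$, with a character $\theta$ and finite-dimensional representations $\mathbf V$ and $\mathbf E$. Let $\mathbf V^\circ\subset\mathbf V$ be a $G$-invariant open set of $\theta$-stable points with trivial stabilizers, and put $P=\mathbf V^\circ/G$. An equivariant polynomial map $s\colon\mathbf V\to\mathbf E$ defines a section of the vector bundle $\mathbf V^\circ\times^G\mathbf E$ on $P$.

**Theorem B.** *Let $Y$ be a connected component of the zero set of this section, with its reduced structure. If $Y$ is smooth, proper and of codimension $\dim\mathbf E$ in $P$, then WMC holds for $Y$.*

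Scholze's theorem is the case where $G$ is a torus and $P$ is projective. Theorem B also covers all smooth complete intersections in Grassmannians and in partial flag varieties of type A. It covers smooth Fano schemes of linear spaces on complete intersections when they have the expected dimension (§6.3).

For arbitrary complete intersections of ample divisors in $X_\Gamma$, we obtain the conjecture up to one step of the filtration.

**Theorem C.** *Let $X$ be a smooth projective variety satisfying WMC. Let $Y$ be the zero scheme of a transversal section of an ample vector bundle on $X$, and put $n=\dim Y$. Then $H^i(Y)$ is pure of weight $i$ for $i\neq n$, and on $H^n(Y)$ we have*
$$\mathrm W_{n+j-1}\subset \mathrm M_j\subset \mathrm W_{n+j+1}\qquad\text{for all } j.$$

In particular, the inertia invariants of $H^n(Y)$ have weights at most $n+1$. For general smooth proper varieties of dimension $n\geq2$, the bound proved in [Ya] is $2n-2$.

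Theorems A and C follow from a result about all smooth affine varieties.

**Theorem D.** *Let $U$ be a smooth affine variety of dimension $d$ over $K$, and let $N$ be the monodromy operator. Then*
$$N^r\colon \operatorname{gr}^{\mathrm W}_{d+r}H^d_c(U)\longrightarrow \operatorname{gr}^{\mathrm W}_{d-r}H^d_c(U)$$
*is injective for every $r\ge0$.*

The construction behind Theorem D also proves [HZ, Conjecture 1.4.2].

**Theorem E.** *Let $\mathcal X$ be an admissible formal $\mathcal O_K$-scheme, or a flat $\mathcal O_K$-scheme of finite type, with smooth generic fibre of pure dimension $d$. Then $R\Psi_{\mathcal X}\mathbb Q_\ell$ is monodromy-pure of weight $0$. That is, the perverse sheaf $\operatorname{gr}^{\mathrm M}_j(R\Psi_{\mathcal X}\mathbb Q_\ell[d])$ is pure of weight $d+j$, in the usual sense for sheaves over a finite field, for every $j$.*

We do not prove WMC in general, and we do not treat $\ell=p$.

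### 1.3. Method and inputs

The main geometric step is Proposition 4.1: every smooth affine variety has a finite cover that is a smooth complete intersection in affine space. For Theorem B, we pass to a $G/T$-bundle over $Y$, where $T\subset G$ is a maximal torus. This bundle is open in a possibly singular toric complete intersection. In both cases we then deform the equations by a small $p$-adic amount.

We use two results proved by perfectoid methods.

**Theorem S** ([Sch, Theorem 9.6]). *WMC holds for a geometrically connected smooth proper variety over $K$ that is a set-theoretic complete intersection in a smooth projective toric variety.*

**Theorem HZ** ([HZ, Theorem 1.4.3]). *Let $\mathcal X$ be an admissible formal $\mathcal O_K$-scheme with smooth generic fibre. Suppose that, étale locally on $\mathcal X$, the generic fibre admits an étale morphism to a closed unit polydisc. Then $R\Psi_{\mathcal X}\mathbb Q_\ell$ is monodromy-pure of weight $0$.*

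Theorem HZ is used only for Theorem E.

## 2. Preliminaries

Varieties need not be connected, and smooth varieties are assumed equidimensional. Toric varieties are split. A section of a vector bundle is *transversal* if it meets the zero section transversally. For maps on cohomology, "equivariant" means $G_K$-equivariant.

### 2.1. Strings

Every representation $V$ below is a subquotient of a finite sum of Tate twists of groups $H^i_c(X)$. The eigenvalues of a lift of geometric Frobenius on $V$ are Weil numbers of integral weights. For smooth proper $X$ this follows from [RZ, dJ]; see [It, §5.3]. The general case follows by resolution of singularities and excision.

Fix a Frobenius lift, and let $V_a$ be the sum of its generalized eigenspaces of weight $a$. The functor $V\mapsto V_a\cong\operatorname{gr}^{\mathrm W}_aV$ is exact, and $NV_a\subset V_{a-2}$.

As a graded vector space with operator $N$, the space $V$ is a direct sum of Jordan blocks, which we call *strings*. A string with weights $b,b-2,\dots,a$ has *centre* $c=(a+b)/2\in\mathbb Z$. On this string $\mathrm M_j=\mathrm W_{c+j}$.

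Write $V\preceq w$ if all centres are at most $w$. Inspecting a single string shows:

* $V\preceq w$ if and only if $N^r\colon V_{w+r}\to V_{w-r}$ is injective for all $r\ge0$.
* $V$ is pure of weight $w$ if and only if all these maps are bijective, or equivalently all centres equal $w$.

These conditions are unchanged by finite extensions of $K$. Theorem D says that $H^d_c(U)\preceq d$.

**Lemma 2.1.**

1. *The condition $V\preceq w$ passes to subrepresentations and extensions.*
2. *Purity of weight $w$ passes to direct summands, and to kernels and cokernels of maps between representations pure of weight $w$.*
3. *Suppose that $V\preceq w+\delta$ and that there is a perfect equivariant pairing $V\otimes V\to\mathbb Q_\ell(-w)$. Then all centres lie in $[w-\delta,w+\delta]$.*

*Proof.* Parts 1 and 2 follow from the criteria above and the exactness of $V\mapsto V_a$. In part 3, the isomorphism $V\cong V^\vee(-w)$ makes the set of centres invariant under $c\mapsto 2w-c$. ∎

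### 2.2. Vanishing and traces

We use the following standard facts [SGA4, XIV, XVII, XVIII].

**(V)** If $U$ is smooth and affine, then $H^i_c(U)=0$ for $i<\dim U$.

**(T)** Let $f$ be separated, flat, of finite type and of pure relative dimension $e$. There is a trace map $R^{2e}f_!\mathbb Q_\ell(e)\to\mathbb Q_\ell$ compatible with base change. On a geometric fibre $Z$ it is $\operatorname{Tr}_Z=\sum_a\mu_a\int_{C_a}$, where the $C_a$ are the reduced irreducible components and the $\mu_a$ are their multiplicities.

A finite surjective morphism $\pi$ between smooth varieties is flat. So (T) shows that $\mathbb Q_\ell$ is a direct summand of $\pi_*\mathbb Q_\ell$.

### 2.3. The Cayley trick

The next lemma is well known.

**Lemma 2.2.** *Let $X$ be smooth and projective, and let $Z$ be the zero scheme of a transversal section $s$ of a bundle $\mathcal E$ of rank $c\geq2$. Let $\mathbb P(\mathcal E)$ be the bundle of rank one quotients, and let $D\subset\mathbb P(\mathcal E)$ be the divisor of the section of $\mathcal O(1)$ defined by $s$. Then $D$ is smooth, and it is geometrically connected if $X$ is. Moreover, $H^i(Z)$ is a direct summand of $H^{i+2c-2}(D)(c-1)$.*

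*Proof.* Locally $D$ is given by $\sum s_jy_j=0$. At a singular point we would have $s=0$ and $\sum y_j\,ds_j=0$, contradicting transversality. The fibres of $D\to X$ are projective spaces of dimension $c-2$ or $c-1$, which gives connectedness.

Let $E=\mathbb P(\mathcal E|_Z)$, with inclusion $\iota\colon E\to D$ and projection $q\colon E\to Z$. The normal bundle of $E$ in $D$ is the kernel of $q^*\mathcal E\to\mathcal O(1)$. Its top Chern class has degree $(-1)^{c-1}$ on each fibre of $q$. The self-intersection formula gives $q_*\iota^*\iota_*q^*=(-1)^{c-1}$. ∎

**Corollary 2.3.** *Let $Z$ be the zero scheme of a transversal section of a sum of line bundles on a smooth projective toric variety $X$. Then WMC holds for $Z$, whether or not $Z$ is connected.*

*Proof.* Replace $X$ by $X\times\mathbb P^2$ and $Z$ by $Z\times\{\mathrm{pt}\}$, so that $c\ge2$. The variety $\mathbb P(\mathcal E)$ is smooth, projective and toric. Apply Theorem S to $D$. ∎

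## 3. Specialization to a nearby fibre

The following is a form of local constancy of Galois representations in $p$-adic families; compare [Kis]. We need it at a point where the family may degenerate.

**Lemma 3.1.** *Let $S\subset\mathbb A^1_K$ be an open neighbourhood of $0$, and let $f\colon\mathcal Z\to S$ be separated and of finite type. After a finite extension of $K$, there are a point $t\in S(K)\setminus\{0\}$ and an equivariant graded map*
$$\sigma\colon H^*_c(\mathcal Z_0)\longrightarrow H^*_c(\mathcal Z_t)$$
*with the following properties.*

1. *The map $\sigma$ preserves cup products.*
2. *If $f$ is flat of pure relative dimension, then $\operatorname{Tr}_{\mathcal Z_t}\circ\,\sigma=\operatorname{Tr}_{\mathcal Z_0}$.*
3. *If $H^0_c(S_{\overline K},R^if_!\mathbb Q_\ell)=0$, then $\sigma$ is injective in degree $i$.*

*Proof.* The sheaf $\mathcal F=\bigoplus_iR^if_!\mathbb Q_\ell$ is lisse on a dense open set $S^\circ\subset S\setminus\{0\}$. Its monodromy group has an open pro-$\ell$ subgroup. So there is a finite étale cover $C^\circ\to S^\circ$ on which its monodromy is pro-$\ell$. Let $C$ be the normalization of $S$ in $C^\circ$. After extending $K$, choose $x\in C(K)$ above $0$.

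Choose an affine neighbourhood $C_1$ of $x$ such that $C_1\setminus\{x\}\subset C^\circ$ and the ideal of $x$ is generated by one function $z_1$. By the $p$-adic implicit function theorem, each of finitely many generators of $\mathcal O(C_1)$ is a power series in $z_1$ with positive radius of convergence. Putting $z_1=\varpi^az$ with $a\gg0$, we obtain a morphism
$$\operatorname{Spec}\mathcal O_K[[z]][1/\varpi]\longrightarrow C_1 .$$
It sends $z=0$ to $x$. It sends the complement $\operatorname{Spec}B$, where $B=\mathcal O_K[[z]][1/(\varpi z)]$, into $C^\circ$.

The ring $\mathcal O_K[[z]]$ is a complete regular local ring, and $\varpi z$ defines a normal crossings divisor. Since $\ell\ne p$, Abhyankar's lemma [SGA1, XIII, 5.2] applies to Galois covers of $\operatorname{Spec}B$ of $\ell$-power degree. Each is trivialized by adjoining roots of $\varpi$ and $z$ and making an unramified extension of $K$. Hence $\mathcal F$ becomes constant over the domain
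$$\widetilde B=\bigcup_m\,(B\otimes_K\overline K)[z^{1/m}].$$
Thus $\mathcal F|_B$ corresponds to a representation $F$ of $\Pi=\operatorname{Gal}(\widetilde B/B)$, which is an extension of $G_K$ by $\widehat{\mathbb Z}(1)$.

The embedding $\widetilde B\subset\overline{K((z))}$ identifies $\Pi$ with the absolute Galois group of $K((z))$. It identifies $F$ with the geometric generic stalk of $\mathcal F$. Specialization along $\operatorname{Spec}K[[z]]\to S$ therefore gives a $\Pi$-equivariant map
$$\mathrm{sp}\colon\mathcal F_{\overline 0}\longrightarrow F,$$
where $\Pi$ acts on the source through $G_K$.

Next, the point $z=\varpi$ of $\operatorname{Spec}B$ maps to a point $t\in S^\circ(K)$. Extend it to a $\overline K$-algebra map $\widetilde B\to\overline K$. This gives an identification $F\cong\mathcal F_{\overline t}$ under which $G_K$ acts through a section of $\Pi\to G_K$. The composite
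$$\sigma\colon\mathcal F_{\overline0}\xrightarrow{\ \mathrm{sp}\ }F\cong\mathcal F_{\overline t}$$
is therefore $G_K$-equivariant.

By base change, these stalks are the compactly supported cohomology of the fibres. Cup products and traces are morphisms of sheaves, which gives 1 and 2. The kernel of $\mathrm{sp}$ consists of the sections over $S_{\overline K}$ supported at $0$, which gives 3. ∎

## 4. Finite covers of affine varieties

In this section the ground field may be any field of characteristic zero. A *cover* is a finite surjective morphism of smooth affine varieties. Pullbacks of bundles are omitted from the notation.

**Proposition 4.1.** *Every smooth affine variety $U$ of dimension $d$ has a cover $U'\to U$ with $[T_{U'}]=d$ in $K_0(U')$. Any such $U'$ is isomorphic to a scheme-theoretic complete intersection in an affine space.*

Call a line bundle $L$ *complemented* if there are line bundles $L=L_1,L_2,\dots,L_r$ with $\bigoplus L_i\cong\mathcal O^r$. Duals, tensor products and pullbacks of complemented line bundles are complemented.

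**Lemma 4.2.** *There is a cover $U_1\to U$ such that $[T_{U_1}]$ is an integer combination of classes of complemented line bundles.*

*Proof.* Embed $U$ as a closed subvariety of $\mathbb A^r$. Let $\mathrm{Fl}_r$ be the variety of complete flags in $r$-space, and let $L_1,\dots,L_r$ be the successive quotients of the universal flag.

Let $F\subset U\times\mathrm{Fl}_r$ consist of the pairs $(u,\text{flag})$ whose $d$-dimensional member is $T_uU$. It is a bundle over $U$ with fibre $\mathrm{Fl}_d\times\mathrm{Fl}_{r-d}$. On $F$, the bundle $T_U$ is filtered with quotients $L_1,\dots,L_d$. The bundle $T_{F/U}$ is filtered with quotients of the form $L_j\otimes L_i^{-1}$. Embed $\mathrm{Fl}_r$ in a projective space by a very ample bundle $A$ that is a product of powers of the $L_i$.

We cut $F$ down to a finite cover, following [KV]. Fix $m>d$, and let $\Lambda$ be the space of forms of degree $m$ on this projective space. Suppose that $F'\subset F$ is a smooth closed subvariety of dimension $d+e$, and that all its fibres over $U$ are nonempty of pure dimension $e>0$.

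Any $m+1$ distinct points impose independent conditions on $\Lambda$. So the forms vanishing on a given component of a geometric fibre $F'_u$ have codimension at least $m+1$. The set of pairs $(u,g)$ such that $g$ vanishes on some component of $F'_u$ is constructible. Its dimension is at most
$$d+\dim\Lambda-(m+1)<\dim\Lambda .$$
A general $g$ therefore cuts every fibre in a nonempty scheme of pure dimension $e-1$. By Bertini's theorem in characteristic zero, it also cuts out a smooth divisor of $F'$.

Starting from $F$ and repeating this step, we reach a smooth variety $U_1$ of dimension $d$ that is finite and surjective over $U$. Its normal bundle in $F$ is a sum of copies of $A^m$. Thus $[T_{U_1}]$ is an integer combination of products of powers of the $L_i$. Since $U_1$ is affine, the universal flag splits over it. So $\bigoplus L_i\cong\mathcal O^r$ on $U_1$, and all these products are complemented. ∎

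**Lemma 4.3.** *Let $U$ be smooth and affine. Let $\Sigma\subset K_0(U)$ be the additive monoid generated by the classes $[L]-[L^k]$, for line bundles $L$ and integers $k\geq1$.*

1. *For each $\alpha\in\Sigma$ there is a cover $U'\to U$ with $[T_{U'}]=[T_U]+\alpha$ in $K_0(U')$.*
2. *If $L$ is complemented, then both $1-[L]$ and $[L]-1$ lie in $\Sigma$.*

*Proof.* (1) The bundle $L^k$ is globally generated, so it has a transversal section $s$. The hypersurface $z^k=s$ in the total space of $L$ is smooth, and it is finite and surjective over $U$. Its normal bundle is $L^k$, so its tangent class is $[T_U]+[L]-[L^k]$. Repeat this for each summand of $\alpha$, pulling back the remaining line bundles at each step.

(2) Write $\bigoplus_{i=1}^rL_i\cong\mathcal O^r$ with $L_1=L$. Taking exterior powers gives
$$\prod_i(1+[L_i]x)=(1+x)^r\quad\text{in }K_0(U)[x].$$
Power sums are integer polynomials in the elementary symmetric functions. Hence $\sum_i[L_i^k]=r$ for every $k\ge1$. It follows that
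$$-\bigl([L]-[L^k]\bigr)=\sum_{i\ge2}\bigl([L_i]-[L_i^k]\bigr)\in\Sigma .$$
So $\Sigma$ contains the group generated by the classes $[L]-[L^k]$.

Suppose that $L$ is generated by $a$ sections. Their Koszul complex is exact, so $(1-[L])^a=0$. Expanding this relation gives
$$1-[L]=\sum_{k=1}^a(-1)^k\binom ak\bigl([L]-[L^k]\bigr).$$
Thus $1-[L]$ lies in that group. ∎

*Proof of Proposition 4.1.* Take $U_1$ as in Lemma 4.2. Comparing ranks shows that $d-[T_{U_1}]$ is an integer combination of classes $1-[L]$ with $L$ complemented. By Lemma 4.3 there is a cover $U'\to U_1$ with $[T_{U'}]=d$.

The last assertion is classical, and we recall the argument. Embed $U'$ in $\mathbb A^r$ with ideal $I$. The conormal module $I/I^2$ is stably free. Adding coordinates that vanish on $U'$ adds free summands to it, so we may assume it is free of rank $c=r-d$. Lift a basis to $f_1,\dots,f_c\in I$. By Nakayama's lemma there is $h\in1+I$ with $hI\subset(f_1,\dots,f_c)$. Then $U'$ is isomorphic to the subscheme of $\mathbb A^{r+1}$ defined by
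$$f_1=\dots=f_c=hy-1=0.\qquad∎$$

## 5. Proofs of Theorems D, A and C

### Proof of Theorem D

The case $d=0$ is trivial, so let $d\geq1$. For a cover $U'\to U$, the representation $H^d_c(U)$ is a direct summand of $H^d_c(U')$. By Proposition 4.1, we may therefore assume that the ideal of $U\subset\mathbb A^r$ is generated by $f_1,\dots,f_c$, with $c=r-d$.

Homogenize the $f_j$ to forms $F_j$ of a common degree. Let $H_\infty\subset\mathbb P^r$ be the hyperplane at infinity. Choose forms $G_j$ of the same degree such that the system $(G_j)_j$ is transversal both on $\mathbb P^r$ and on $H_\infty$. Put
$$Y_t=\{(1-t)F_j+tG_j=0\ \text{ for all }j\}\subset\mathbb P^r .$$
Both transversality conditions hold for all but finitely many $t$. Let $S\subset\mathbb A^1$ consist of these good values together with $0$. Let $f\colon\mathcal Z\to S$ be the family of affine parts $Y_t\setminus H_\infty$.

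By the Jacobian criterion, $f$ is smooth of relative dimension $d$. Also $\mathcal Z$ is affine, and $\mathcal Z_0=U$. Applying (V) to the fibres gives $R^if_!\mathbb Q_\ell=0$ for $i<d$. The Leray spectral sequence then gives
$$H^0_c(S_{\overline K},R^df_!\mathbb Q_\ell)=H^d_c(\mathcal Z).$$
This group vanishes by (V), because $\dim\mathcal Z=d+1$. By Lemma 3.1, after extending $K$ there is an equivariant injection
$$H^d_c(U)\hookrightarrow H^d_c(Y_t\setminus H_\infty)$$
for some $t\in S(K)\setminus\{0\}$.

Consider the exact sequence
$$0\to\operatorname{coker}\bigl(H^{d-1}(Y_t)\to H^{d-1}(Y_t\cap H_\infty)\bigr)\to H^d_c(Y_t\setminus H_\infty)\to H^d(Y_t).$$
Both $Y_t$ and $Y_t\cap H_\infty$ satisfy WMC by Corollary 2.3. So the cokernel is pure of weight $d-1$, and the last term is pure of weight $d$. Lemma 2.1(1) gives $H^d_c(Y_t\setminus H_\infty)\preceq d$, and hence $H^d_c(U)\preceq d$. ∎

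### Proof of Theorem A

Put $n=\dim Y$, and let $V^i$ be the quotient of $H^i(Y)$ in the statement. We first show that
$$V^i=0\ \text{ for } i<n,\qquad V^n\preceq n. \tag{5.1}$$

In case 1, write $\pi_*\mathbb Q_\ell=\mathbb Q_\ell\oplus\mathcal F$. By hypothesis the stalks of $\mathcal F$ vanish outside $U$. Hence
$$V^i\cong H^i(X_{\overline K},\mathcal F)=H^i_c(U_{\overline K},\mathcal F).$$
This is a direct summand of $H^i_c(\pi^{-1}U)$. Since $\pi^{-1}U$ is smooth and affine, (5.1) follows from (V) and Theorem D.

In case 2, let $g$ be one of the given generators, and let $D_g$ be an ample divisor that it fixes pointwise. Let $e_g$ be the averaging projector of $\langle g\rangle$. The projector $1-e_g$ kills $H^*(D_g)$. The long exact sequence of the pair $(Y,D_g)$ then gives
$$H^i(Y)/H^i(Y)^g\cong(1-e_g)H^i_c(Y\setminus D_g).$$
The representation $V^i$ embeds in the direct sum of these spaces over the generators $g$. Each $Y\setminus D_g$ is smooth and affine, so (5.1) follows again.

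The Poincaré pairing is perfect on $\pi^*H^*(X)$ in case 1, and on $H^*(Y)^\Delta$ in case 2. So $V^*$ is identified with the orthogonal complement of that subspace, and the pairing
$$V^i\otimes V^{2n-i}\to\mathbb Q_\ell(-n)$$
is perfect. Therefore $V^i=0$ for $i\neq n$, and $V^n$ is pure of weight $n$ by Lemma 2.1(3) with $\delta=0$. In case 1, the last assertion follows from $H^i(Y)\cong H^i(X)\oplus V^i$. ∎

### Proof of Theorem C

Suppose first that $Y$ is a smooth ample divisor. By weak Lefschetz, $H^i(Y)\cong H^i(X)$ for $i<n$. This and Poincaré duality give purity for $i\neq n$.

In degree $n$, (V) gives an exact sequence
$$0\to H^n(X)\to H^n(Y)\to H^{n+1}_c(X\setminus Y).$$
Theorem D and Lemma 2.1(1) give $H^n(Y)\preceq n+1$. By Lemma 2.1(3), every centre is $n-1$, $n$ or $n+1$. This is equivalent to the stated inclusions.

Now suppose that the ample bundle $\mathcal E$ has rank $c\ge2$. By the projective bundle formula, $\mathbb P(\mathcal E)$ satisfies WMC. The divisor $D$ of Lemma 2.2 is smooth and ample, of dimension $n+2c-2$. Apply the first case to $D$, and pass to the summand $H^i(Y)$ of $H^{i+2c-2}(D)(c-1)$. ∎

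**Remark.** Let $X$ be smooth and projective of dimension $n$, with a smooth hyperplane section $D$. The primitive part of $H^n(X)$ is a quotient of $H^n_c(X\setminus D)$. The condition $\preceq n$ does not pass to quotients, which is why this argument does not prove WMC in general.

## 6. Nonabelian complete intersections

### 6.1. Open subsets of singular toric complete intersections

**Proposition 6.1.** *Let $Q$ be a smooth toric variety, not necessarily proper, and let $s_1,\dots,s_c$ be sections of line bundles $L_1,\dots,L_c$ on $Q$. Let $Z^\circ$ be a nonempty open subscheme of their common zero scheme, of pure dimension $e=\dim Q-c$. After a finite extension of $K$, there exist:*

* *a smooth projective variety $X$ of dimension $e$ satisfying WMC;*
* *an equivariant graded map $\sigma\colon H^*_c(Z^\circ)\to H^*(X)$ preserving cup products;*
* *an equivariant map $\tau\colon H^{2e}(X)(e)\to\mathbb Q_\ell$ with $\tau\circ\sigma=\operatorname{Tr}_{Z^\circ}$.*

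*Proof.* Linearize each $L_j$ for the torus of $Q$. Let $\Lambda_j$ be the span of the weight components of $s_j$, and put $\Lambda=\prod_j\Lambda_j$. For $s'\in\Lambda$, let $Z(s')$ be its zero scheme.

*Step 1: the general member.* We claim that there is a dense open set $\Lambda^\circ\subset\Lambda$ with the following property. Let $s'\in\Lambda^\circ(\overline K)$, and let $C$ be a reduced irreducible component of $Z(s')$. Then, over a finite extension of $K$, there is a proper birational morphism $\widetilde C\to C$ with $\widetilde C$ open in a smooth projective variety $X_C$ satisfying WMC.

Let $O$ be one of the finitely many torus orbits in $Q$. It is itself a torus, and its closure $\overline O$ is a toric variety. A weight vector in $\Lambda_j$ vanishes either everywhere or nowhere on $O$. So either $\Lambda_j$ restricts to zero on $O$, or, after trivializing $L_j|_O$, its image is spanned by a finite nonempty set $A_j$ of characters of $O$. Let $J$ be the set of indices of the second kind.

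Choose a smooth projective toric compactification $\widetilde O$ of $O$ whose fan refines both a completion of the fan of $\overline O$ and the normal fans of the convex hulls of the $A_j$, $j\in J$. This is possible by equivariant completion, the toric Chow lemma and toric resolution [CLS]. It has two properties:

* An open set $\widetilde O'\subset\widetilde O$ maps properly to $\overline O$, by the identity on $O$.
* Each $A_j$ spans a base-point-free linear system on $\widetilde O$.

By Bertini's theorem, for general $s'$ the corresponding members of these linear systems meet transversally. Call their intersection $X_O$. It satisfies WMC by Corollary 2.3, and $X_O\cap O=Z(s')\cap O$. Let $\Lambda^\circ$ be a dense open set on which this holds for all $O$.

Given $C$, let $O$ be the orbit containing its generic point. Then $C\cap O$ is an irreducible component of $X_O\cap O$. Its closure $X_C$ in $\widetilde O$ is a connected component of $X_O$. Taking $\widetilde C=X_C\cap\widetilde O'$ proves the claim.

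*Step 2: specialization.* Choose $s'\in\Lambda^\circ(K)$, and put $s(t)=(1-t)s+ts'$, where $s=(s_j)_j$. Let
$$S=\{t:s(t)\in\Lambda^\circ\}\cup\{0\}\subset\mathbb A^1 .$$
In the total space of the family $Z(s(t))$ over $S$, take the open locus where the fibres have the minimal possible local dimension $e$. Remove the closed subset $(Z(s)\setminus Z^\circ)\times\{0\}$, and call the result $\mathcal Z$. It is a relative complete intersection, so it is flat over $S$. Also $\mathcal Z_0=Z^\circ$.

Lemma 3.1 gives $t\neq0$ and an equivariant map $H^*_c(Z^\circ)\to H^*_c(\mathcal Z_t)$ preserving products and traces.

Extend $K$ so that the reduced irreducible components $C_a$ of $\mathcal Z_t$ are geometrically irreducible, and let $\mu_a$ be their multiplicities. Each $C_a$ is open in a component of $Z(s(t))$. By Step 1, after a further extension, there are proper birational morphisms $\widetilde C_a\to C_a$ with $\widetilde C_a$ open and dense in a smooth projective variety $X_a$ satisfying WMC.

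Put $X=\coprod_aX_a$, and let $\sigma$ be the composite
$$H^*_c(Z^\circ)\to H^*_c(\mathcal Z_t)\to\bigoplus_aH^*_c(\widetilde C_a)\to H^*(X).$$
The second arrow is proper pullback and the third is extension by zero. Both preserve products. By (T), the map $\tau=\sum_a\mu_a\int_{X_a}$ has the required property. ∎

### 6.2. Proof of Theorem B

The comparison of quotients by $G$ and by a maximal torus goes back to Ellingsrud–Strømme [ES] and Martin [Ma]. The use of Poincaré duality at the end follows [Sch].

Extend $K$ so that $G$ is split and, working one component at a time, $Y$ is geometrically connected. Put $n=\dim Y$. Choose a split maximal torus and a Borel subgroup $T\subset B\subset G$, and put $m=\dim G/B$. Then $\dim G/T=2m$.

*Step 1: the toric variety.* Let $\mathbf V_T\subset\mathbf V$ be the open set of points that are $\theta$-stable for $T$ and have trivial $T$-stabilizer. By the Hilbert–Mumford criterion [Kin], it contains $\mathbf V^\circ$. It is invariant under the torus of matrices diagonal in a weight basis of $\mathbf V$, since that torus commutes with $T$. Hence $Q=\mathbf V_T/T$ is a smooth quasi-projective toric variety.

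The open subset $\mathbf V^\circ/T\subset Q$ is a $G/T$-bundle over $P$. Let $\rho\colon Y^\circ\to Y$ be its restriction to $Y$.

In a weight basis of $\mathbf E$, the coordinates of $s$ are $c=\dim\mathbf E$ sections of line bundles on $Q$. Their zero scheme has an open subscheme $Z^\circ$ with $Z^\circ_{\rm red}=Y^\circ$. It is geometrically irreducible, of dimension $n+2m=\dim Q-c$. Thus $H^*_c(Z^\circ)=H^*_c(Y^\circ)$, and $\operatorname{Tr}_{Z^\circ}=\mu\int_{Y^\circ}$ for an integer $\mu\geq1$. Let $X,\sigma,\tau$ be given by Proposition 6.1.

*Step 2: a class with nonzero square on the fibres.* Factor $\rho$ as
$$Y^\circ\xrightarrow{\ a\ }Y_B\longrightarrow Y,$$
where $Y_B$ is the associated $G/B$-bundle. The variety $Y_B$ is proper. The morphism $a$ is smooth with geometric fibres $B/T\cong\mathbb A^m$. So the trace is an isomorphism $Ra_!\mathbb Q_\ell(m)[2m]\cong\mathbb Q_\ell$, and
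$$H^{2m}_c(Y^\circ)(m)\cong H^0(Y_B).$$
Let $\gamma$ be the $G_K$-invariant class corresponding to $1$. On a geometric fibre of $\rho$, it restricts to a generator of the line $H^{2m}_c(G/T)(m)\cong H^0(G/B)$.

We claim that $\kappa=\int_{G/T}\gamma^2$ is nonzero. By the comparison theorem we may check this over $\mathbb C$. Choose a maximal compact subgroup $G_0\subset G(\mathbb C)$ such that $T_0=G_0\cap T(\mathbb C)$ is a maximal torus of $G_0$.

The compact orientable manifold $G_0/T_0$ is totally real and half-dimensional in $(G/T)(\mathbb C)$. Multiplication by $\sqrt{-1}$ identifies its tangent bundle with its normal bundle. Its self-intersection number is therefore $\pm\chi(G_0/T_0)$, which is plus or minus the order of the Weyl group. So the line $H^{2m}_c(G/T)$ contains a class with nonzero square, and $\kappa\neq0$.

*Step 3: splitting.* Define equivariant maps
$$\alpha\colon H^i(Y)\to H^{i+2m}(X)(m),\qquad \alpha(x)=\sigma(\rho^*x\cup\gamma).$$
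For $x\in H^i(Y)$ and $y\in H^{2n-i}(Y)(n)$, the projection formula gives
$$\tau\bigl(\alpha(x)\cup\alpha(y)\bigr)=\mu\int_{Y^\circ}\rho^*(x\cup y)\cup\gamma^2=\mu\kappa\int_Yx\cup y .$$
By Poincaré duality on $Y$, the rule
$$z\longmapsto\bigl(y\mapsto(\mu\kappa)^{-1}\tau(z\cup\alpha(y))\bigr)$$
defines an equivariant left inverse of $\alpha$. Thus $H^i(Y)$ is a direct summand of $H^{i+2m}(X)(m)$, which is pure of weight $i$. ∎

### 6.3. Examples

The variety of flags of dimensions $k_1<\dots<k_r$ in a space of dimension $k_{r+1}>k_r$ has the form $\mathbf V^\circ/G$, with
$$\mathbf V=\bigoplus_{i=1}^r\operatorname{Hom}(K^{k_i},K^{k_{i+1}}),\qquad G=\prod_{i=1}^r\mathrm{GL}_{k_i}.$$
Here $\mathbf V^\circ$ consists of the tuples of injective maps. Its complement has codimension at least two. So every section of $\mathbf V^\circ\times^G\mathbf E$ comes from an equivariant polynomial map.

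Every line bundle on this flag variety comes from a character of $G$. Theorem B therefore applies to all its smooth set-theoretic complete intersections.

On a Grassmannian with tautological subbundle $\mathcal S$, the theorem applies to smooth zero loci, of the expected dimension, of sections of any sum of Schur functors of $\mathcal S^\vee$. The bundles $\bigoplus_j\operatorname{Sym}^{d_j}\mathcal S^\vee$ give Fano schemes of complete intersections. Adding line bundles to $\bigwedge^2\mathcal S^\vee$ or $\operatorname{Sym}^2\mathcal S^\vee$ gives complete intersections of Plücker hypersurfaces in symplectic or orthogonal Grassmannians.

## 7. Proof of Theorem E

The assertion is Zariski local on $\mathcal X$. By Elkik [El, Théorème 7], an affine admissible formal scheme with smooth generic fibre is the completion of a flat affine $\mathcal O_K$-scheme of finite type with smooth generic fibre. The nearby cycles of a scheme and of its completion agree [Hu, §3.5]. So we may assume that $\mathcal X=\operatorname{Spec}A$ is algebraic. Put $U=\mathcal X_K$.

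*Step 1: reduction to a stably trivial tangent bundle.* Let $U'\to U$ be the cover given by Proposition 4.1. Multiply a finite set of $\mathcal O(U)$-algebra generators of $\mathcal O(U')$ by a power of $\varpi$, so that they become integral over $A$. They generate a finite $A$-algebra $A'$ that is flat over $\mathcal O_K$ and has generic fibre $U'$.

Let $\pi\colon\mathcal X'=\operatorname{Spec}A'\to\mathcal X$. By (T) and proper base change, $R\Psi_{\mathcal X}\mathbb Q_\ell$ is a Galois-equivariant direct summand of $\pi_*R\Psi_{\mathcal X'}\mathbb Q_\ell$. Finite pushforward is exact on perverse sheaves and preserves purity. So it preserves monodromy-purity, as does passing to a direct summand. We may therefore assume that $[T_U]=d$ in $K_0(U)$.

*Step 2: étale coordinates on $\mathcal X\times\mathbb A^c$.* Choose a closed embedding $\mathcal X\subset\mathbb A^r_{\mathcal O_K}$. The normal bundle of $U$ is stably free. After adding coordinates that vanish on $\mathcal X$, it is free of rank $c=r-d$. Choose $\nu_1,\dots,\nu_c\in A^r$ whose images form a basis of it, and define
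$$\varphi\colon\mathcal X\times\mathbb A^c\to\mathbb A^r_{\mathcal O_K},\qquad \varphi(u,v)=u+\sum_iv_i\nu_i(u).$$

On the generic fibre, $d\varphi=\Theta_0+\sum_iv_i\Theta_i$. Here the maps $\Theta_i\colon T_U\oplus\mathcal O^c\to\mathcal O^r$ are defined on $U$, and $\Theta_0$ is an isomorphism. The polynomial
$$J(v)=\det\Bigl(1+\sum_iv_i\Theta_i\Theta_0^{-1}\Bigr)\in A[1/\varpi][v_1,\dots,v_c]$$
has constant term $1$. For $a\gg0$ we therefore have $J(\varpi^av)\in1+\varpi A[v]$. This element is a unit in the $\varpi$-adic completion of $A[v]$.

Hence $(u,v)\mapsto\varphi(u,\varpi^av)$ induces an étale morphism from the rigid generic fibre of the completion of $\mathcal X\times\mathbb A^c$ to the closed unit polydisc of dimension $r$. By Theorem HZ, $R\Psi_{\mathcal X\times\mathbb A^c}\mathbb Q_\ell$ is monodromy-pure of weight $0$.

*Step 3: descent.* Let $q\colon\mathcal X\times\mathbb A^c\to\mathcal X$ be the projection. Nearby cycles commute with smooth pullback, and $q^*[c]$ is exact on perverse sheaves. So
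$$\operatorname{gr}^{\mathrm M}_j\bigl(R\Psi_{\mathcal X\times\mathbb A^c}\mathbb Q_\ell[d+c]\bigr)\cong q^*\operatorname{gr}^{\mathrm M}_j\bigl(R\Psi_{\mathcal X}\mathbb Q_\ell[d]\bigr)[c].$$
The left side is pure of weight $d+c+j$. Purity can be checked after a smooth surjective pullback [BBD, §5.1]. Therefore $\operatorname{gr}^{\mathrm M}_j(R\Psi_{\mathcal X}\mathbb Q_\ell[d])$ is pure of weight $d+j$. ∎

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BKV] F. Binda, H. Kato, A. Vezzani, *On the p-adic weight-monodromy conjecture for complete intersections in toric varieties*, Invent. Math. (2025); arXiv:2207.00369.

[CLS] D. Cox, J. Little, H. Schenck, *Toric Varieties*, Amer. Math. Soc., 2011.

[Da] J.-F. Dat, *Théorie de Lubin–Tate non-abélienne et représentations elliptiques*, Invent. Math. 169 (2007).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

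[El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. Éc. Norm. Supér. 6 (1973).

[ES] G. Ellingsrud, S. A. Strømme, *On the Chow ring of a geometric quotient*, Ann. of Math. 130 (1989).

[Hu] R. Huber, *Étale Cohomology of Rigid Analytic Varieties and Adic Spaces*, Vieweg, 1996.

[HZ] D. Hansen, B. Zavyalov, *Arithmetic properties of ℓ-adic étale cohomology and nearby cycles of rigid analytic spaces*, arXiv:2301.01800.

[It] T. Ito, *Weight-monodromy conjecture for p-adically uniformized varieties*, Invent. Math. 159 (2005); arXiv:math/0301201.

[IZ] K. Ito, H. Zou, *Semisimplicity, purity and Mumford–Tate conjecture for hyper-Kähler varieties*, arXiv:2610.07890.

[Kin] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[Kis] M. Kisin, *Local constancy in p-adic families of Galois representations*, Math. Z. 230 (1999).

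[KV] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map*, Bull. London Math. Soc. 36 (2004).

[Ma] S. Martin, *Symplectic quotients by a nonabelian group and by its maximal torus*, arXiv:math/0001002.

[Mi] Y. Mieda, *Note on weight-monodromy conjecture for p-adically uniformized varieties*, arXiv:1411.5959.

[RZ] M. Rapoport, Th. Zink, *Über die lokale Zetafunktion von Shimuravarietäten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik*, Invent. Math. 68 (1982).

[Sch] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012); arXiv:1111.4914.

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[SGA4] M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, Tome 3, Lecture Notes in Math. 305.

[We] P. Wear, *Perfectoid covers of abelian varieties and the weight-monodromy conjecture*, arXiv:2303.05610.

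[Ya] Y. Yamamura, *Weights in étale cohomology over mixed-characteristic local fields and applications to anabelian geometry*, arXiv:2608.01089.
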